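\documentclass[11pt,reqno]{amsart}
\usepackage{amssymb,amsmath}
\usepackage[margin=1.05in]{geometry}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{question}[theorem]{Question}
\theoremstyle{definition}
\newtheorem*{con}{Conventions}
\newtheorem{example}[theorem]{Example}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}

\DeclareMathOperator{\PGL}{PGL}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\SO}{SO}
\DeclareMathOperator{\dist}{dist}
\newcommand\ZZ{\mathbb{Z}}
\newcommand\QQ{\mathbb{Q}}
\newcommand\RR{\mathbb{R}}
\newcommand\HH{\mathbb{H}}
\newcommand\PP{\mathbb{P}}
\newcommand\LL{\mathcal{L}}
\newcommand\Ax{\mathrm{Ax}}

\title[Projective convex cocompactness]{Projective convex cocompactness: crossing cones and relative hyperbolicity}
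\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
For every $d\geq 5$, we construct a Zariski dense convex cocompact subgroup of $\PGL_d(\RR)$ which divides no convex set and is not hyperbolic relative to any collection of proper subgroups. No such group exists for $d\leq 4$. Our groups are amalgams of two products along $\ZZ^2$. To construct them, we introduce calibrated hyperbolic lattices and prove a combination theorem for two such lattices.
\end{abstract}

\maketitle

\section{Introduction}

Let $\Gamma$ be a discrete subgroup of $\PGL_d(\RR)$ which preserves a properly convex open subset of $\PP(\RR^d)$, and assume that its action there is convex cocompact. To our knowledge, all known strongly irreducible groups of this kind are either uniform lattices of higher rank or relatively hyperbolic. We show that this dichotomy fails for every $d\geq 5$ (Theorem \ref{thm:main}). This bound on $d$ is optimal (Theorem \ref{thm:low}).

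The smallest of our groups is easy to describe. Let $S$ be a closed surface of genus two, and let $c\subset S$ be a non-separating simple closed curve. The group is the fundamental group of
\[
(S\times c)\cup(c\times S)\subset S\times S,
\]
and it acts convex cocompactly in $\PP(\RR^5)$. In this case the construction is explicit and the proof is elementary.

\subsection{The question of relative hyperbolicity}

An open set $\Omega\subset\PP(\RR^d)$ is \emph{properly convex} if it is convex and bounded in some affine chart. Let $\Gamma\subset\PGL_d(\RR)$ be an infinite discrete subgroup preserving $\Omega$. Its \emph{full orbital limit set} consists of all accumulation points in $\partial\Omega$ of all $\Gamma$-orbits in $\Omega$. The \emph{convex core} is the convex hull of this set in $\Omega$. Following Danciger--Gu\'eritaud--Kassel \cite{DGK}, we say that $\Gamma$ is \emph{convex cocompact} if, for some $\Omega$, the convex core is non-empty and has compact quotient. This holds in particular if $\Gamma$ \emph{divides} $\Omega$, i.e., if $\Omega/\Gamma$ is compact.

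Word hyperbolic convex cocompact groups are closely tied to Anosov representations \cite{DGK, Zimmer}. There are also non-hyperbolic ones. Uniform lattices in $\mathrm{SL}_n(\RR)$ divide the projectivized cone of positive definite matrices. Benoist \cite{Benoist} found groups which divide non-symmetric domains and are hyperbolic relative to virtually abelian subgroups; further examples are given in \cite{BDL, CLM}. Danciger--Gu\'eritaud--Kassel asked how general such relative hyperbolicity is \cite[Appendix~A]{DGK}.

One cannot insist that the peripheral subgroups be virtually abelian. This is shown by the free products of \cite{DGK2} and by the divisible convex sets of Blayac--Viaggi \cite{BV}, whose peripheral subgroups are products of $\ZZ$ with hyperbolic lattices. These groups are nevertheless relatively hyperbolic, which leaves the following weakest form of the question.

\begin{question}\label{q}
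Let $\Gamma\subset\PGL_d(\RR)$ be a strongly irreducible convex cocompact group which does not divide a symmetric domain of higher rank. Is $\Gamma$ relatively hyperbolic?
\end{question}

The answer is positive for Coxeter groups generated by reflections \cite{DGKLM} and for fundamental groups of closed irreducible orientable $3$-manifolds \cite{IZ3}. Moreover, the structure theory of Islam--Zimmer \cite{IZrel} and Weisman \cite{Weisman} gives a precise description of large classes of relatively hyperbolic convex cocompact groups.

\subsection{Crossing cones}

Our main result answers Question \ref{q} in the negative.

\begin{theorem}\label{thm:main}
For every $d\geq5$, there is a torsion-free Zariski dense convex cocompact subgroup of $\PGL_d(\RR)$ which is not relatively hyperbolic and which divides no properly convex open subset of $\PP(\RR^d)$.
\end{theorem}

We deduce this from a combination theorem. Roughly speaking, a cocompact hyperbolic lattice $G$ is \emph{calibrated along} $\gamma\in G$ if the closed geodesic of $\gamma$ has a wide collar, and the projection of this collar onto the geodesic extends to a map on the whole manifold which is contracting away from the geodesic; see Definition \ref{defn:cal}. Such lattices exist in every dimension (Proposition \ref{prop:exist}).

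\begin{theorem}\label{thm:comb}
For $i=1,2$, let $G_i\subset\SO_0(n_i,1)$ be a lattice calibrated along $\gamma_i$, where $n_i\geq2$. Then the group
\[
\Gamma=\bigl(G_1\times\langle\gamma_2\rangle\bigr)\ast_{\langle\gamma_1\rangle\times\langle\gamma_2\rangle}\bigl(\langle\gamma_1\rangle\times G_2\bigr)
\]
is isomorphic to a Zariski dense convex cocompact subgroup of $\PGL_{n_1+n_2+1}(\RR)$.
\end{theorem}

Each factor of $\Gamma$ divides a cone over a round ball, just as the peripheral subgroups in \cite{BV} do. The new feature is that the two cones cross along a triangle, and that the apex of each cone lies on the boundary of the base of the other. The gluing pattern is that of the flip graph manifolds of Kapovich--Leeb \cite{KL}, but our pieces are closed manifolds.

To make the cones cross, we multiply the standard representation of $G_i$ by a character. Such twists of surface groups were studied by Barbot \cite{Barbot} in the range where they are Anosov. We use a critical twist, for which $\gamma_i$ fixes a null vector. A ping-pong argument then produces an invariant convex set with compact quotient. The remaining step is to show that this set captures the limit points of \emph{every} orbit. It is here that we need the closed geodesic to be the only place where the calibration fails to contract.

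\subsection{Low dimensions}

The following complement is a short consequence of a theorem of Islam--Zimmer \cite{IZfaces} and Benz\'ecri's theorem \cite{Benzecri}.

\begin{theorem}[Islam--Zimmer + Benz\'ecri]\label{thm:low}
If $d\leq4$, then every strongly irreducible convex cocompact subgroup of $\PGL_d(\RR)$ is relatively hyperbolic.
\end{theorem}

\begin{con}
A group is \emph{relatively hyperbolic} if it is hyperbolic relative to a finite, possibly empty, collection of proper subgroups. A subgroup of $\PGL_d(\RR)$ is \emph{strongly irreducible} if all its finite index subgroups are irreducible. Distances in a properly convex open set refer to the Hilbert metric. This metric is proper and projectively invariant, and closed metric neighbourhoods of convex sets are convex; see \cite[\S1]{CLT}.
\end{con}

\section{Calibrated lattices}\label{section:cal}

Let $n\geq2$. We write vectors of $\RR^{n+1}$ as $(a,b,u)$, with $a,b\in\RR$ and $u\in\RR^{n-1}$, and let $\SO_0(n,1)$ be the identity component of the orthogonal group of $ab-|u|^2$. It preserves
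\[
\LL=\{a,b\geq0,\ |u|^2\leq ab\}\qquad\text{and}\qquad \HH^n=\{x\in\LL \mid ab-|u|^2=1\}.
\]
Define functions $s$ and $r\geq0$ on $\HH^n$ by
\[
a=e^{s}\cosh r,\qquad b=e^{-s}\cosh r,\qquad |u|=\sinh r .
\]
Thus $r$ is the distance to the geodesic $\Ax=\{u=0\}$, and $s$ is the arclength coordinate of the nearest point on $\Ax$. We have $|\nabla s|=1/\cosh r$.

\begin{definition}\label{defn:cal}
Let $G\subset\SO_0(n,1)$ be a torsion-free cocompact lattice containing an element $\gamma(a,b,u)=(e^\ell a,e^{-\ell}b,u)$ with $\ell>0$. We say that $G$ is \emph{calibrated along $\gamma$} if there are a homomorphism $\tau:G\to\RR$ and a function $h:\HH^n\to\RR$ with the following properties.
\begin{enumerate}
\item[(C1)] We have $h(gx)=h(x)+\tau(g)$ for all $g\in G$ and $x\in\HH^n$.
\item[(C2)] We have $h=s$ on $\{r\leq10\}$.
\item[(C3)] If $g\in G\setminus\langle\gamma\rangle$, then $\dist(\Ax,g\Ax)\geq10$.
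\item[(C4)] The function $h$ is $1$-Lipschitz, and it is locally $\frac34$-Lipschitz at all points whose distance to $G\cdot\Ax$ exceeds $1$.
\end{enumerate}
\end{definition}

For such a lattice we put $\hat g=e^{\tau(g)}g$. By (C1) and (C2), we have $\tau(\gamma)=\ell$, so that
\begin{equation}\label{eq:gamma}
\hat\gamma(a,b,u)=(e^{2\ell}a,\ b,\ e^{\ell}u).
\end{equation}

\subsection{Existence}

The following example is all that is needed for $d=5$.

\begin{example}[Genus two]\label{ex:pentagon}
Let $P\subset\HH^2$ be a right-angled pentagon with consecutive sides $e_1,\ldots,e_5$, where $e_2$ and $e_5$ have length $10$. We place it so that $e_1\subset\Ax$, $e_2\subset\{s=0\}$ and $e_5\subset\{s=\delta\}$ with $\delta>0$. Let $\sigma_i$ be the reflection in $e_i$, let $W=\langle\sigma_1,\ldots,\sigma_5\rangle$, and let $W_1=\langle\sigma_1,\sigma_2,\sigma_5\rangle$. The group $W_1$ preserves $\Ax$. The lines through $e_3$ and $e_4$ are at distance $10$ from $\Ax$, so that $\{r\leq10\}\subset W_1P$.

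Let $W$ act on $\RR$ by letting $\sigma_2$ and $\sigma_5$ be the reflections in $0$ and $\delta$, and letting the other generators act trivially. The restriction of $s$ to $P$ extends to a continuous $W$-equivariant function $h:\HH^2\to\RR$. It agrees with $s$ on $W_1P$, which gives (C2).

Let $x,y,z$ be a basis of $(\ZZ/2)^3$, and let $G$ be the kernel of the homomorphism $W\to(\ZZ/2)^3$ which sends $\sigma_1,\ldots,\sigma_5$ to
\[
x,\quad y,\quad x,\quad x+y+z,\quad z .
\]
Adjacent sides receive distinct non-zero vectors, so $G$ is torsion-free. The sum of the three coordinates records the orientation character on $\HH^2$, and the sum of the last two records the one on $\RR$. Hence $G$ is the fundamental group of a closed orientable surface of area $4\pi$, and it acts on $\RR$ by translations. This gives (C1). The group $G\cap W_1$ is generated by the translation $\gamma=(\sigma_5\sigma_2)^2$.

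Suppose that $g\in G$ maps a point of $\Ax=W_1e_1$ into $W_1P$. Since $P$ is a strict fundamental domain for $W$, and the stabilizers of points of $e_1$ lie in $W_1$, we get $g\in W_1$. This gives (C3). Finally, we have $W=GW_1$, so that $W\cdot\Ax=G\cdot\Ax$. Thus (C4) follows from the equality $|\nabla h|=1/\cosh r$ on $P$ and the inequality $1/\cosh 1<3/4$.
\end{example}

In higher dimensions we use the cut-and-double construction which Agol introduced to produce short geodesics \cite{Agol}; see also \cite{BT, BHW}. We need two results about a torsion-free cocompact arithmetic lattice $G_0\subset\SO_0(n,1)$ defined by a quadratic form.
\begin{itemize}
\item If two quasiconvex subgroups of $G_0$ intersect trivially, then any two finite index subgroups of them which avoid a certain finite subset of $G_0\setminus\{1\}$ generate their free product, and this free product is quasiconvex \cite{Gitik}.
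\item Every quasiconvex subgroup $Q\subset G_0$ is separable \cite{BHW}. By Scott's criterion \cite{Scott}, every compact subset of $\HH^n/Q$ therefore embeds in an intermediate finite cover of $\HH^n/G_0$.
\end{itemize}

\begin{proposition}\label{prop:exist}
For every $n\geq2$, there is a calibrated lattice in $\SO_0(n,1)$.
\end{proposition}

\begin{proof}
Let $G_0$ be as above. Choose two hyperplanes $H_0$ and $H_1$ at distance $\delta>0$ which are rational over the field of definition of the quadratic form. Their stabilizers in $G_0$ act cocompactly on them and intersect trivially. After conjugating, we have $H_0=\{s=0\}$ and $H_1=\{s=\delta\}$. Put
\[
w=10+\delta,\qquad Z=\{0\leq s\leq\delta,\ r\leq w+4\delta\},\qquad R=\mathrm{diam}(Z)+2\delta .
\]
A point $x\in H_1$ satisfies $\sinh\dist(x,H_0)=\sinh\delta\cosh r(x)$. Hence $\dist(x,H_0)\geq2\delta$ if $r(x)\geq w$.

By residual finiteness, there are finite index subgroups $N_0$ and $N_1$ of the two stabilizers, preserving the sides of $H_0$ and $H_1$, such that $Q=\langle N_0,N_1\rangle=N_0\ast N_1$ is quasiconvex. We claim that, after shrinking $N_0$ and $N_1$, the following hold for all $q\in Q$ and $i,j\in\{0,1\}$.
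\begin{enumerate}
\item[(a)] If $\dist(H_i,qH_j)\leq R$, then $q\in N_iN_j$.
\item[(b)] If $qZ\cap Z\neq\emptyset$, then $q=1$.
\end{enumerate}
Indeed, by cocompactness, the elements violating (a) form finitely many double cosets $N_iqN_j$. The letters of a shortest reduced word in such a double coset occur in the reduced word of each of its elements. Moreover, only finitely many elements violate (b). It thus suffices to remove finitely many non-trivial letters from $N_0$ and $N_1$.

The quotients $\Sigma_i=H_i/N_i$ are now disjoint embedded closed hypersurfaces in $\HH^n/Q$. Embed the closed $R$-neighbourhood of $\Sigma_0\cup\Sigma_1$ in a finite cover of $\HH^n/G_0$, and cut this cover along $\Sigma_0\cup\Sigma_1$. By (a) and (b), the set $Z$ embeds in one of the resulting components $M$. Write $\partial M=\partial_0\sqcup\partial_1$, where $\partial_i$ comes from $\Sigma_i$. By (a), a path in $M$ of length less than $2\delta$ from $\partial_1$ to $\partial_0$ lifts to a path from $H_1$ to $H_0$ in $\{0\leq s\leq\delta\}$. It therefore starts in $Z\cap\{r<w\}$.

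Let $f_0=\min\{\delta,\frac12\dist_M(\cdot,\partial_0)\}$. Let $\chi:M\to[0,1]$ be equal to $1$ on $Z\cap\{r\leq w\}$, equal to $0$ outside $Z$, and affine in $r$ in between. Define
\[
f=\chi s+(1-\chi)f_0:M\to[0,\delta].
\]
Then $f=0$ on $\partial_0$ and $f=\delta$ on $\partial_1$. On $Z\cap\{r\leq w\}$ we have $|\nabla f|=1/\cosh r$. Elsewhere, the local Lipschitz constant of $f$ is at most $\frac12+\frac{\delta}{4\delta}=\frac34$.

The double of $M$ is a closed orientable hyperbolic manifold $\HH^n/G$. The double of $Z$ is an embedded tube of radius greater than $10$ around a closed geodesic, whose holonomy $\gamma$ is the product of the reflections in $H_1$ and $H_0$. The functions $f$ and $-f$ on the two halves define a map $\HH^n/G\to\RR/2\delta\ZZ$. A suitable lift $h$ of this map satisfies (C1)--(C4).
\end{proof}

\subsection{Two properties of the twisted action}

In this subsection, $G$ is calibrated along $\gamma$.

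\begin{lemma}\label{lem:expand}
Let $g\in G\setminus\langle\gamma\rangle$, and let $x\in\LL$ satisfy $|u|\leq\frac15\sqrt{ab}$. Then
\[
e^{\tau(g)}\,b(gx)\geq400\,b(x)\qquad\text{and}\qquad e^{-\tau(g)}\,a(gx)\geq400\,a(x).
\]
\end{lemma}

\begin{proof}
By homogeneity and continuity, it suffices to treat $x\in\HH^n$. Then $\tanh r(x)\leq1/5$, so that $r(x)<1$. By (C3), we have $r(gx)\geq9$. Let $z$ be the point with $r(z)=9$ on the perpendicular from $gx$ to $\Ax$. Then $h(z)=s(gx)$ and $h(gx)=s(x)+\tau(g)$. Since $h$ is $1$-Lipschitz, the number $\kappa=\tau(g)+s(x)-s(gx)$ satisfies $|\kappa|\leq r(gx)-9$. The ratios $e^{\tau(g)}b(gx)/b(x)$ and $e^{-\tau(g)}a(gx)/a(x)$ are equal to
\[
e^{\pm\kappa}\,\frac{\cosh r(gx)}{\cosh r(x)}\geq e^{9-r(gx)}\cdot\frac{e^{r(gx)}}{4}>400 . \qedhere
\]
\end{proof}

\begin{lemma}\label{lem:null}
Let $v\in\partial\LL$, and suppose that $\inf_{g\in G}b(\hat gv)>0$. Then there is a $g\in G$ such that $\hat gv$ is a positive multiple of $(0,1,0)$.
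\end{lemma}

\begin{proof}
Note that $v\neq0$. Let $B$ be the bilinear form associated to $ab-|u|^2$, and let $x(t)$ be a unit speed geodesic ray in $\HH^n$ with endpoint $[v]$. Then $B(x(t),v)$ is a constant multiple of $e^{-t}$. Choose $g_t\in G$ such that $g_tx(t)$ stays in a fixed compact set. With constants $c_i$ independent of $t$, we have
\[
b(g_tv)\leq c_1B(g_tx(t),g_tv)=c_2e^{-t},\qquad \tau(g_t)=h(g_tx(t))-h(x(t))\leq c_3-h(x(t)).
\]
Thus $b(\hat g_tv)\leq c_4e^{-t-h(x(t))}$, and the hypothesis implies that $t+h(x(t))$ is bounded above.

By (C4), this function of $t$ is non-decreasing, and it increases by at least $1/4$ on $[t_0,t_0+1]$ whenever $\dist(x(t_0),G\cdot\Ax)>2$. Hence the ray eventually stays within distance $2$ of $G\cdot\Ax$. By (C3), it eventually stays within distance $2$ of a single translate of $\Ax$. It follows that some $\hat gv$ is a positive multiple of $(1,0,0)$ or $(0,1,0)$. The first case is excluded, as $b(\hat gv)>0$.
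\end{proof}

\section{Ping-pong with two cones}\label{section:pp}

In this section and the next, we keep the notation of Theorem \ref{thm:comb}. We write
\[
A=\langle\gamma_1\rangle\times\langle\gamma_2\rangle,\qquad \Gamma_1=G_1\times\langle\gamma_2\rangle,\qquad\Gamma_2=\langle\gamma_1\rangle\times G_2,
\]
and we always let $\{i,j\}=\{1,2\}$. Every element of $\Gamma\setminus A$ is a \emph{reduced word}, i.e., a product of letters taken alternately from $\Gamma_1\setminus A$ and $\Gamma_2\setminus A$. The number of letters is its \emph{length}. Elements of $A$ have length zero.

\subsection{The representation}

Let $V$ be the vector space of dimension $d=n_1+n_2+1$ with coordinates
\[
(a_1,a_2,b,u_1,u_2),\qquad a_1,a_2,b\in\RR,\quad u_i\in\RR^{n_i-1}.
\]
We call $(a_i,b,u_i)$ the \emph{$i$-th block} of a vector. Note that the two blocks share the coordinate $b$. Let $g\in G_i$ act by $\hat g$ on the $i$-th block, leaving $a_j$ and $u_j$ unchanged. By \eqref{eq:gamma}, the element $\gamma_j$ only rescales $a_j$ and $u_j$, so it commutes with $G_i$. We obtain a representation $\rho:\Gamma\to\GL(V)$, and we write $gx=\rho(g)x$. The function $|u_j|^2/a_j$ is $\Gamma_i$-invariant.

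For $x,x'\in V$, put
\[
D(x,x')=a_1a_1'+a_2a_2'+bb',\qquad \langle x,x'\rangle=D(x,x')+2u_1\cdot u_1'+2u_2\cdot u_2'.
\]
Let $\rho^\ast$ be the dual representation with respect to this inner product. If $J(a,b,u)=(b,a,-u)$, then $g\in G_i$ acts through $\rho^\ast$ by $e^{-\tau(g)}JgJ$ on the $i$-th block, and again leaves $a_j$ and $u_j$ unchanged.

For $\alpha_1,\alpha_2\geq0$, consider the closed convex cone
\[
K(\alpha_1,\alpha_2)=\bigl\{a_1,a_2,b\geq0,\ \ |u_1|\leq\alpha_1\sqrt{a_1b},\ \ |u_2|\leq\alpha_2\sqrt{a_2b}\bigr\}.
\]
It is invariant under $\rho(A)$ and $\rho^\ast(A)$. If $x\in K(\alpha_1,\alpha_2)$ and $x'\in K(\beta_1,\beta_2)$, then $2|u_i\cdot u_i'|\leq\alpha_i\beta_i(a_ia_i'+bb')$. Therefore
\begin{equation}\label{eq:pair}
\bigl|\langle x,x'\rangle-D(x,x')\bigr|\leq(\alpha_1\beta_1+\alpha_2\beta_2)\,D(x,x').
\end{equation}
We will use the cones $T\subset P_i\subset X_i\subset X_i^+$, where $T=K(0,0)$ and
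\begin{align*}
P_1&=K(1,0), & X_1&=K(1,\tfrac1{10}), & X_1^+&=K(2,\tfrac15),\\
P_2&=K(0,1), & X_2&=K(\tfrac1{10},1), & X_2^+&=K(\tfrac15,2).
\end{align*}
The cone $P_i$ is the product of the self-dual cone $\LL$ in the $i$-th block with the ray $\{a_j\geq0\}$. It is invariant under $\rho(\Gamma_i)$ and $\rho^\ast(\Gamma_i)$. Our base point is $o=(1,1,1,0,0)\in T$.

\begin{lemma}\label{lem:pp}
If $g\in\Gamma_i\setminus A$ and $x\in X_j^+$, then $b(gx)\geq400\,b(x)$ and $gx\in X_i$. The same holds for $\rho^\ast$.
\end{lemma}

\begin{proof}
Since $A$ preserves $b$ and all the cones, we may assume that $g\in G_i\setminus\langle\gamma_i\rangle$. The $i$-th block of $x$ satisfies the hypothesis of Lemma \ref{lem:expand}, whose first inequality gives $b(gx)\geq400\,b(x)$. For $\rho^\ast$, we apply the second inequality to the image of this block under $J$. In both cases the $i$-th block remains in $\LL$, while $a_j$ and $u_j$ are unchanged and
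\[
|u_j|\leq2\sqrt{a_j\,b(x)}\leq\tfrac1{10}\sqrt{a_j\,b(gx)}. \qedhere
\]
\end{proof}

By induction, every element $g$ of length $m$ satisfies
\begin{equation}\label{eq:growth}
b(go)\geq400^m .
\end{equation}

\begin{corollary}\label{cor:discrete}
The homomorphism $\Gamma\to\PGL(V)$ induced by $\rho$ is injective and has discrete image.
\end{corollary}

\begin{proof}
The function $g\mapsto b(go)\,b(g^{-1}o)$ is well-defined and continuous on $\PGL(V)$, and takes the value $1$ at the identity. By \eqref{eq:growth}, it is at least $400^2$ on $\Gamma\setminus A$. By \eqref{eq:gamma}, the group $A$ embeds as a discrete group of diagonal matrices. Hence some neighbourhood of the identity contains the image of no non-trivial element of $\Gamma$.
\end{proof}

\subsection{The invariant domain}

The Bass--Serre tree of $\Gamma$ has vertices $g\Gamma_i$ and edges $gA$. To a vertex $v=g\Gamma_i$ we attach the cones $P_v=\rho(g)P_i$ and $P_v^\ast=\rho^\ast(g)P_i$. Let $\Lambda=\bigcup_vP_v$ and $\Lambda^\ast=\bigcup_vP^\ast_v$.

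Removing the base edge $A$ cuts the tree into two halves. A vertex $v\neq\Gamma_i$ in the half containing $\Gamma_i$ has the form $g\Gamma_k$, where $g$ is a reduced word whose leftmost letter is in $\Gamma_i$ and whose rightmost letter is not in $\Gamma_k$. Lemma \ref{lem:pp} thus shows that
\begin{equation}\label{eq:sides}
P_v\cup P_v^\ast\subset X_i\quad\text{for every vertex $v$ in the half containing $\Gamma_i$.}
\end{equation}

Let $U$ be the interior of the cone $\{x\in V\mid\langle x,x'\rangle\geq0\text{ for all }x'\in\Lambda^\ast\}$, and let $\Omega=\PP(U)$. Both sets are $\Gamma$-invariant. Define
\[
N=K(\tfrac34,\tfrac34)\cap\{a_1a_2b>0\}.
\]

\begin{lemma}\label{lem:domain}
We have $N\subset U$ and $\Lambda\subset\overline U\subset K(1,1)$. In particular, the set $\Omega$ is non-empty and properly convex, and $a_1,a_2,b$ are positive on $U$. Moreover, the relative interior of each $P_v$ lies in $U$.
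\end{lemma}

\begin{proof}
By \eqref{eq:sides}, we have $\Lambda^\ast\subset X_1\cup X_2$. Since $\frac45+\frac4{50}<1$, inequality \eqref{eq:pair} shows that $K(\frac45,\frac45)$ pairs non-negatively with $\Lambda^\ast$. The set $N$ lies in the interior of this cone, so $N\subset U$. Pairing with $P_1$ and $P_2$ shows that both blocks of a vector in $\overline U$ lie in $\LL$. This means that $\overline U\subset K(1,1)$.

To prove that $\Lambda\subset\overline U$, we check that $P_v$ pairs non-negatively with $P^\ast_{v'}$ for all vertices $v,v'$. If $v=v'$, we may assume that $v=\Gamma_i$, and we apply \eqref{eq:pair} to two vectors in $P_i$. If $v\neq v'$, we may assume that the base edge separates $v$ from $v'$, and we apply \eqref{eq:sides} and \eqref{eq:pair}.

Finally, the convex set $P_i\subset\overline U$ contains the point $o\in U$, so its relative interior lies in $U$.
\end{proof}

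\section{Convex cocompactness}\label{section:cc}

Let $Y_v\subset\Omega$ be the projectivization of the relative interior of $P_v$, and let $Y=\bigcup_vY_v$. Let $C$ be the closure in $\Omega$ of the convex hull of $Y$, and let $\overline C$ be its closure in $\PP(V)$. Note that $\overline C$ contains the class of every non-zero finite sum of vectors in $\Lambda$. We show that $C/\Gamma$ is compact, and then that $C$ contains the convex core.

\subsection{Cocompactness}

\begin{proposition}\label{prop:cocompact}
The quotient $C/\Gamma$ is compact.
\end{proposition}

\begin{proof}
The set $Y_{\Gamma_i}$ fibres over $\HH^{n_i}$, with fibre parametrized by $a_j>0$. The group $G_i$ acts cocompactly on the base, and $\langle\gamma_j\rangle$ acts cocompactly on the fibres. Hence $Y$ is the union of the translates of a compact set. It thus suffices to show that $C$ lies in a bounded neighbourhood of $Y$.

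Normalizing $b=1$, we see that $A$ acts cocompactly on $\PP(N)\subset\Omega$. So there is an $R>0$ such that $\PP(N)$ lies in the $R$-neighbourhood of $A\cdot[o]\subset Y_{\Gamma_1}\cap Y_{\Gamma_2}$.

Let $x\in X_1\cap U$ and $y\in X_2\cap U$. We claim that the segment from $[x]$ to $[y]$ meets $\PP(N)$. Rescale so that $b(x)=b(y)=1$, and let $z=x+y$. Then $b(z)=2$, and by the Cauchy--Schwarz inequality
\[
|u_1(z)|\leq\sqrt{a_1(x)}+\tfrac1{10}\sqrt{a_1(y)}\leq\sqrt{\tfrac{101}{100}\,a_1(z)}\leq\tfrac34\sqrt{a_1(z)\,b(z)} .
\]
The corresponding bound for $u_2$ holds by symmetry. Thus $z\in N$, as claimed.

Now let $p\in Y_{v_0}$ and $p'\in Y_{v_m}$, where $v_0,\ldots,v_m$ is a geodesic in the tree. By \eqref{eq:sides} and the claim, applied to the translate of each edge of this geodesic to the base edge, the segment $[p,p']$ contains points $p_1,\ldots,p_m$ such that $p_k$ is within distance $R$ of both $Y_{v_{k-1}}$ and $Y_{v_k}$. Put $p_0=p$ and $p_{m+1}=p'$. The closed $R$-neighbourhood of $Y_{v_k}$ is convex, so it contains $[p_k,p_{k+1}]$. These subsegments cover $[p,p']$, whatever the order of the points $p_k$. Hence every segment with endpoints in $Y$ lies within distance $R$ of $Y$.

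By induction on $k$, the convex hull of $k+1$ points of $Y$ lies within distance $kR$ of $Y$. Indeed, a point of this hull lies on a segment $[q,p']$, where $p'\in Y$ and $q$ is within distance $(k-1)R$ of some $p\in Y$. This segment lies in the closed $(k-1)R$-neighbourhood of $[p,p']$. By Carath\'eodory's theorem, the set $C$ lies within distance $(d-1)R$ of $Y$.
\end{proof}

\subsection{Limits of long words}

Put $\varphi(x)=\langle x,o\rangle=a_1+a_2+b$. On the cone $K(1,1)$, the function $\varphi$ is comparable to the norm. The next proof is a version of Doeblin's argument for Markov chains: at each letter we split off a fixed proportion of the vector.

\begin{lemma}\label{lem:long}
For every $y\in U$, there is an integer $m_0$ with the following property. If $g\in\Gamma$ has length $m\geq m_0$, then $gy=c+x$, where $c$ is a finite sum of vectors in $\Lambda$, where $x\in K(1,1)$, and where
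\[
\varphi(x)\leq(2/3)^{m-m_0}\,\varphi(gy).
\]
\end{lemma}

\begin{proof}
Choose $\varepsilon>0$ with $y-\varepsilon o\in U$, and choose $m_0\geq1$ with $\varepsilon\,400^{m_0}>100^{m_0}\,b(y)$. Write $g=g_m\cdots g_1$ as a reduced word, with $g_k\in\Gamma_{i_k}\setminus A$. Put $y_k=g_k\cdots g_1y\in U$ and $y_0=y$.

We first show that the sequence $y_k$ enters the ping-pong cones. By \eqref{eq:growth}, we have $b(y_{m_0})\geq\varepsilon\,400^{m_0}$. So there is an $l$ with $1\leq l\leq m_0$ and $b(y_l)\geq100\,b(y_{l-1})$. Let $j\neq i_l$. The function $|u_j|^2/a_j$ takes the same value at $y_{l-1}$ and $y_l$. As $y_{l-1}\in K(1,1)$, this value is at most $b(y_{l-1})\leq b(y_l)/100$. Since $y_l\in K(1,1)$, we conclude that $y_l\in X_{i_l}$.

We now define vectors $x_k\in X_{i_k}$ for $l\leq k\leq m$, starting with $x_l=y_l$. Given $x_k=(a_1,a_2,b,u_1,u_2)$ with $k<m$, put
\[
c_k=\tfrac12(a_1,a_2,b,0,0)\in T,\qquad x_{k+1}=g_{k+1}(x_k-c_k).
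\]
Then $x_k-c_k\in X_{i_k}^+$, so that $x_{k+1}\in X_{i_{k+1}}$ by Lemma \ref{lem:pp}. By construction,
\[
gy=x_m+\sum_{k=l}^{m-1}g_m\cdots g_{k+1}c_k ,
\]
and each term of the sum lies in $\Lambda$.

It remains to bound $\varphi(x_m)$. Put $z_k=\rho^\ast(g_{k+1}^{-1}\cdots g_m^{-1})\,o$. For $k<m$, Lemma \ref{lem:pp} gives $z_k\in X_{i_{k+1}}$. Since $i_k\neq i_{k+1}$, inequality \eqref{eq:pair} yields
\[
0\leq\langle x_k,z_k\rangle\leq\tfrac65D(x_k,z_k)\leq3\,\langle c_k,z_k\r\rangle .
\]
Therefore $\langle x_{k+1},z_{k+1}\rangle=\langle x_k-c_k,z_k\rangle\leq\frac23\langle x_k,z_k\rangle$. As $\langle x_l,z_l\rangle=\varphi(gy)$ and $\langle x_m,z_m\rangle=\varphi(x_m)$, the lemma follows.
\end{proof}

\subsection{Limits of words of bounded length}

\begin{lemma}\label{lem:face}
Let $\eta\in\overline U$. If $\langle\eta,z\rangle=0$ for some non-zero $z\in P_i$, then $\eta\in\Lambda$.
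\end{lemma}

\begin{proof}
By symmetry, we take $i=1$. Recall that $\eta\in K(1,1)$. If $u_2(\eta)=0$, then $\eta\in P_1$. So assume that $u_2(\eta)\neq0$, which forces $a_2(\eta)>0$. Let $v\in\LL$ be the first block of $\eta$. The number $\langle\eta,z\rangle$ is the sum of two non-negative terms, one from the first block and one from $a_2$. Hence $a_2(z)=0$, and $v$ is orthogonal to a non-zero vector of $\LL$. Thus $v\in\partial\LL$.

For every $g\in G_1$, we have $g\eta\in\overline U\subset K(1,1)$, so that
\[
b(\hat gv)\geq|u_2(\eta)|^2/a_2(\eta)>0 .
\]
By Lemma \ref{lem:null}, there is a $g\in G_1$ with $a_1(g\eta)=0$ and $u_1(g\eta)=0$. Then $g\eta\in P_2$.
\end{proof}

\begin{lemma}\label{lem:short}
Let $y\in U$, and let $g_1,g_2,\ldots$ be distinct elements of $\Gamma$ of bounded length. If $g_ky/\varphi(g_ky)$ converges to $\eta$, then $\eta\in\Lambda$.
\end{lemma}

\begin{proof}
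We are free to pass to subsequences and to multiply all $g_k$ on the left by a fixed element. Consider the geodesics in the tree from the base edge to the edges $g_kA$. We may assume that they all have the same length and that, for each position, the edges in that position are either all equal or pairwise distinct. Translate the last edge of their common initial segment to the base edge. Up to symmetry, we are then in one of the following two cases.
\begin{enumerate}
\item All $g_k$ lie in $A$.
\item We have $g_k=f_kr_k$, where the $f_k\in G_1$ lie in distinct cosets $f_k\langle\gamma_1\rangle$, and each $r_k$ either lies in $A$ or is a reduced word whose leftmost letter is in $\Gamma_2$.
\end{enumerate}
We may also assume that $g_ko/\varphi(g_ko)$ converges to a vector $\xi$. We claim that $\langle\xi,z\rangle=0$ for some non-zero $z\in P_1$.

In case (1), one of the coordinates $a_1,a_2,b$ vanishes at $\xi$, and we take for $z$ the corresponding basis vector. In case (2), we have $r_ko\in X_2\cap U$. So the first block of $g_ko$ is a positive multiple of a point of $\HH^{n_1}$ within distance $1$ of $f_k\Ax$. By (C3), the geodesics $f_k\Ax$ leave every compact set. Hence the first block of $\xi$ lies in $\partial\LL$, and the claim follows from the self-duality of $\LL$.

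Choose $\lambda>0$ such that $\lambda o-y$ and $\lambda y-o$ lie in $U$. Both $\langle\cdot,z\rangle$ and $\varphi$ are non-negative on the invariant cone $U$, so that
\[
0\leq\frac{\langle g_ky,z\rangle}{\varphi(g_ky)}\leq\lambda^2\,\frac{\langle g_ko,z\rangle}{\varphi(g_ko)}\longrightarrow0 .
\]
Thus $\langle\eta,z\rangle=0$, and Lemma \ref{lem:face} applies.
\end{proof}

\begin{proposition}\label{prop:cc}
The convex core of $\Gamma$ in $\Omega$ is non-empty and has compact quotient.
\end{proposition}

\begin{proof}
Let $[\eta]\in\partial\Omega$ be the limit of a sequence $[g_ky]$ with $y\in U$. After passing to a subsequence, the $g_k$ are distinct, and their lengths are either bounded or tend to infinity. In the first case $[\eta]\in\overline C$ by Lemma \ref{lem:short}. In the second case $[\eta]\in\overline C$ by Lemma \ref{lem:long}.

Conversely, let $\xi\in\overline C\cap\partial\Omega$. By Proposition \ref{prop:cocompact}, we can write $\xi=\lim g_kp_k$, where the points $p_k\in C$ converge to some $p\in C$. The Hilbert distance from $g_kp_k$ to $g_kp$ tends to zero, so $\xi=\lim g_kp$.

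Thus the full orbital limit set equals the compact set $\overline C\cap\partial\Omega$. Consequently, the convex core is a closed invariant subset of $C$, and it has compact quotient. It contains $[o]$, since the three vertices of the triangle $\PP(T)$ are limit points of $A\cdot[o]$.
\end{proof}

\section{Zariski density and relative hyperbolicity}\label{section:proofs}

We can now prove Theorem \ref{thm:comb} and Theorem \ref{thm:main}.

\begin{proof}[Proof of Theorem \ref{thm:comb}]
By Corollary \ref{cor:discrete} and Proposition \ref{prop:cc}, only Zariski density remains to be shown. Let $\mathfrak h$ be the Lie algebra of the Zariski closure of $\rho(\Gamma)$ in $\GL(V)$.

The twist $e^\tau$ is trivial on the commutator subgroup of $G_i$. Hence, by Borel's density theorem, the Zariski closure contains $\SO_0(n_i,1)$ acting on the $i$-th block. It then also contains the homothety $\hat\gamma_i\gamma_i^{-1}$ of this block, which has infinite order. So $\mathfrak h$ contains the coordinate projection $I_i$ onto the $i$-th block.

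For $v\in\RR^{n_i-1}$, the subalgebra $\mathfrak{so}(n_i,1)\subset\mathfrak h$ contains the maps
\[
(a_i,b,u_i)\mapsto(2v\cdot u_i,\ 0,\ bv)\qquad\text{and}\qquad(a_i,b,u_i)\mapsto(0,\ 2v\cdot u_i,\ a_iv).
\]
Up to sign, the bracket with $I_j$ extracts from each of them the part which has $b$ as its source or target. It follows that $\mathfrak h$ contains the elementary matrices, in both directions, between $b$ and each coordinate of $u_i$, and between $a_i$ and each coordinate of $u_i$. These pairs form a connected graph on the set of all coordinates. Thus $\mathfrak h$ contains $\mathfrak{sl}(V)$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
Let $n_1=2$ and $n_2=d-3$. Choose calibrated lattices $G_1$ and $G_2$ (Example \ref{ex:pentagon} and Proposition \ref{prop:exist}), and let $\Gamma\subset\PGL_d(\RR)$ be the group provided by Theorem \ref{thm:comb}. It is torsion-free, being an amalgam of torsion-free groups. By the Mayer--Vietoris sequence, its cohomological dimension is at most $n_2+1=d-2$. Since a properly convex open subset of $\PP(\RR^d)$ is contractible of dimension $d-1$, the group $\Gamma$ divides no such set.

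Suppose that $\Gamma$ is hyperbolic relative to a finite collection of subgroups. We use two standard facts \cite{Osin}: every subgroup isomorphic to $\ZZ^2$ lies in a conjugate $H$ of a peripheral subgroup, and $gHg^{-1}\cap H$ is finite for every $g\notin H$. Choose such an $H$ containing $A$. If $g\in G_i$, then $g$ commutes with $\gamma_j$, so $gHg^{-1}\cap H$ contains the infinite group $\langle\gamma_j\rangle$. Hence $g\in H$. As $G_1$ and $G_2$ generate $\Gamma$, we get $H=\Gamma$. Therefore $\Gamma$ is not relatively hyperbolic.
\end{proof}

\subsection{Optimality of the dimension}

We use the following theorem of Islam--Zimmer \cite{IZfaces}. A group acting convex cocompactly on $\Omega$ is hyperbolic relative to a possibly empty collection of virtually abelian subgroups of rank two if and only if every open face of $\Omega$ in the ideal boundary of the convex core has dimension at most one.

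\begin{proof}[Proof of Theorem \ref{thm:low}]
Let $\Gamma$ be strongly irreducible and act convex cocompactly on $\Omega\subset\PP(\RR^d)$, with $d\leq4$. Such a group is not virtually $\ZZ^2$. It therefore suffices to rule out a two-dimensional open face containing a point $\xi$ of the ideal boundary of the convex core. Assume that such a face exists. Then $d=4$, and the face spans a supporting plane of $\Omega$.

Choose an affine chart in which this plane is at infinity and the origin lies in the convex core. The recession cone of $\Omega$ in this chart has non-empty interior $\Omega'$, and $\xi$ is the direction of a vector $v\in\Omega'$. As $t\to\infty$, the pointed domains $(t^{-1}\Omega,v)$ converge to $(\Omega',v)$. They are projectively equivalent to the pointed domains $(\Omega,tv)$. The points $tv$ lie in the convex core, so suitable $\Gamma$-translates of them accumulate at a point of $\Omega$.

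By Benz\'ecri's theorem \cite{Benzecri}, the group $\PGL_4(\RR)$ acts properly on the space of pointed properly convex open sets. It follows that $\Omega$ is projectively equivalent to $\Omega'$. The cone in $\RR^4$ over $\Omega$ is thus the direct sum of a ray and a three-dimensional cone. The decomposition of a properly convex cone into indecomposable summands is unique, so a finite index subgroup of $\Gamma$ preserves the span of each summand. This contradicts strong irreducibility.
\end{proof}

Since our groups divide no convex set, our construction does not decide Question \ref{q} for groups which do.

\end{document}
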